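# Internal DLA on groups of polynomial growth: the limit shape and sharp fluctuations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that internal diffusion limited aggregation has a deterministic limit shape on every group of polynomial growth. The shape is the harmonic ball of a sub-Laplacian on the asymptotic cone. When the growth degree is at least four, the Hausdorff distance between the cluster of $n$ particles and the divisible sandpile is of order exactly $\sqrt{\log n}$. This second result needs no symmetry, only upper bounds on volume growth and on the heat kernel.

## 1. Introduction

In internal diffusion limited aggregation (IDLA), independent random walkers start one after another from a vertex $o$. Each settles at the first unoccupied vertex it visits. Let $A_n$ be the set occupied by the first $n$ walkers.

### Previous results

On $\mathbb Z^d$ the limit shape is a Euclidean ball, by Lawler, Bramson and Griffeath [LBG]. Asselah–Gaudillière [AG1] and Jerison–Levine–Sheffield [JLS1, JLS2] bounded the fluctuations by $O(\log n)$ for $d=2$ and $O(\sqrt{\log n})$ for $d\ge3$. For $d\ge 3$ this order is attained infinitely often [AG2]. On groups of exponential growth, Blachère and Brofferio [BB] proved a shape theorem in terms of level sets of the Green function.

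For general groups of polynomial growth, Blachère [Bl] proved bounds on the cluster that do not identify a shape. Duminil-Copin, Lucas, Yadin and Yehudayoff [DLYY] showed that a sharp inner bound by metric balls would imply a sharp outer bound. They recorded the problem: "On groups with polynomial growth, the existence of the limiting shape is unknown." To my knowledge it has remained open, even for the discrete Heisenberg group; see [BSY] for a recent account of the literature.

### The shape theorem

Let $\Gamma$ be an infinite finitely generated group of polynomial growth of degree $d$, with identity $o$. The walk steps from $x$ to $xs$ with probability $\mu(s)$, where $\mu$ is symmetric and has finite generating support.

We recall the asymptotic cone; see [Br]. By theorems of Gromov and Malcev, $\Gamma$ has a finite-index subgroup $\Lambda$ that is a cocompact lattice in a simply connected nilpotent Lie group $N$. Identify $N$ with its Lie algebra. Write $N=V_1\oplus\dots\oplus V_k$, where $V_i$ is a complement of the $(i+1)$st term of the lower central series in the $i$th. Then $d=\sum i\dim V_i$. We write $\xi_i$ for the $V_i$-component of $\xi$.

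Let the dilation $T_r$ act on $V_i$ by $r^i$. The polynomial group laws
$$\xi*_r\xi'=T_{1/r}(T_r\xi\cdot T_r\xi')$$
converge coefficientwise, as $r\to\infty$, to a Carnot group law $*$. Normalize Lebesgue measure on $N$ so that $\Lambda$ has covolume $[\Gamma:\Lambda]$. Write $\Gamma=\bigsqcup_{j\in\mathcal J}\Lambda e_j$, with $o$ among the $e_j$, and define $\pi:\Gamma\to N$ by $\pi(ze_j)=z$.

The walk determines a sub-Laplacian $\mathcal L$ on $(N,*)$, defined in (6.4). If $\Gamma=\Lambda$, it is $\frac12\sum_s\mu(s)X_{s_1}^2$, where $X_y$ is the left-invariant vector field equal to $y$ at $0$.

**Theorem 1.** There is a unique compactly supported $w\in L^1(N)$ that is nonnegative, continuous off $0$, positive near $0$, and satisfies
$$\mathcal Lw=\mathbf 1_{\{w>0\}}-\delta_0 .$$
The set $\Omega=\{w>0\}\cup\{0\}$ is open, has volume one and null boundary, and satisfies $\overline\Omega\subset T_\lambda\Omega$ for all $\lambda>1$. Almost surely, for every $\varepsilon\in(0,1)$ and all large $n$,
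$$\pi^{-1}\big(T_{(1-\varepsilon)n^{1/d}}\Omega\big)\subset A_n\subset\pi^{-1}\big(T_{(1+\varepsilon)n^{1/d}}\Omega\big).$$

The equation implies that $\Omega$ is a *harmonic ball*: $\int_\Omega f=f(0)$ whenever $\mathcal Lf=0$ near $\overline\Omega$. For the Heisenberg group, $\Omega$ is neither a limit of word-metric balls nor a superlevel set of the Green function (Section 7).

### The fluctuation theorem

Consider an infinite connected graph with closed balls $B(x,R)$. Let $P$ be a symmetric stochastic kernel with $P(x,y)\ge p_0>0$ for neighbours and $P(x,y)=0$ for distinct non-neighbours. Assume that for some integer $d\ge1$ and all $R,t\ge1$,
$$|B(x,R)|\le CR^d,\qquad P^t(x,y)\le Ct^{-d/2}e^{-c\operatorname{dist}(x,y)^2/t}.\tag{H}$$
This holds for the groups above [HS]. It also holds for $\mathbb Z^d$ with arbitrary conductances bounded above and below [De], after adding holding probabilities to make the kernel symmetric. Holding does not change IDLA.

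Put $\Delta=P-I$. The *divisible sandpile odometer* $v_n$ of Levine and Peres [LP] is the least nonnegative function with $n\mathbf 1_o+\Delta v_n\le1$. Put $D_n=\{v_n>0\}$.

**Theorem 2.** Assume (H) with $d\ge4$. There are constants $c,C>0$ such that:

1. Almost surely, for all large $n$, we have $\{v_n\ge C\log n\}\subset A_n$, and the Hausdorff distance between $A_n$ and $D_n$ is at most $C\sqrt{\log n}$.
2. With probability tending to one, $A_n$ contains a vertex at distance at least $c\sqrt{\log n}$ from $D_n$.

Theorem 2 covers every group of polynomial growth that is not virtually abelian. For $d\le3$ the method gives a non-sharp bound, which suffices for Theorem 1. We claim no rate for the deterministic convergence of $D_n$ to $\Omega$.

### Method

We use the main idea of Bou-Rabee and Gwynne [BG1], who constructed harmonic balls in Liouville quantum gravity and applied them to IDLA on mated-CRT maps [BG2]. They define the shape by an obstacle problem and control it by a Harnack-type estimate. A small odometer forces a small mass, and a heat kernel bound shows that a set of small mass is hard to cross. This requires no knowledge of the boundary. They credit [JLS1, DLYY] as inspiration. Section 4 proves versions of this estimate down to the lattice scale.

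The main new ingredient is a concentration inequality for the IDLA odometer, valid with no prior information on the cluster (Lemma 3). It shows that the *expected* odometer solves the obstacle problem up to an additive error $O(\log n)$ when $d\ge4$. A related use of the abelian property, through the Efron–Stein inequality, appears in [BSY].

## 2. Preliminaries

Sections 2–5 assume only (H). Constants $c,C$ may change from line to line. Let $\tau_S$ be the exit time from $S$. Let $P_S^t$ and $G_S$ be the heat kernel and Green function killed on leaving $S$, and let $G$ be the unkilled Green function.

By (H), the expected displacement in at most $t$ steps is at most $C\sqrt t$. The strong Markov property at the exit time then gives
$$\mathbb P_x(\tau_{B(x,R)}\le t)\le C\sqrt t/R.\tag{2.1}$$
For finite $S$, (H) gives $P^t(x,S)\le\frac12$ once $t\ge C|S|^{2/d}$. Hence $\mathbb P_x(\tau_S>t)\le2\exp(-ct|S|^{-2/d})$. Splitting time in half, and taking a geometric mean with (H), we obtain
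$$\mathbb E_x\tau_S\le C|S|^{2/d},\qquad P^t_S(x,y)\le Ct^{-d/2}\exp\Big(-\frac{c\operatorname{dist}(x,y)^2}{t}-\frac{ct}{|S|^{2/d}}\Big).\tag{2.2}$$
For $d\ge3$, summing (H) over time gives
$$G(x,y)\le C(1+\operatorname{dist}(x,y))^{2-d},\qquad\sum_{x\in S}G(x,y)\le C|S|^{2/d}.\tag{2.3}$$

**Odometers.** Let $u_n(x)$ be the number of steps taken from $x$ by the first $n$ walkers, holding steps included. Put $m_n=\mathbb Eu_n$. These walkers all stay in $U=B(o,n)$. Counting arrivals and departures, and using the symmetry of $P$, gives
$$n\mathbf 1_o(x)+\Delta m_n(x)=\mathbb P(x\in A_n).\tag{2.4}$$

For real $n>1$, call $f\ge0$ a *supersolution* if $n\mathbf 1_o+\Delta f\le1$. By (2.4), $m_{\lceil n\rceil}$ is a finitely supported supersolution. An infimum of supersolutions is a supersolution. So $v_n$ exists, is finitely supported and increases with $n$, and $v_n\le m_n$ for integer $n$.

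Put $\sigma_n=n\mathbf 1_o+\Delta v_n$. Then $\sigma_n=1$ on $D_n$, since otherwise $v_n$ could be lowered at one vertex. Off $D_n$ we have $\sigma_n\ge0$. Thus
$$0\le\sigma_n\le1,\qquad\sum\sigma_n=n,\qquad v_n(o)\ge n-1,\qquad cn\le|D_n|\le n.\tag{2.5}$$
The lower bound on $|D_n|$ holds because $\sigma_n$ is supported within distance one of $D_n$.

**The abelian property** [DF]. We allow each vertex an integer capacity $\kappa(x)\ge1$. A walker then settles at the first vertex that is not full. Ordinary IDLA has $\kappa\equiv1$.

Give each vertex $x$ an independent stack of instructions with law $P(x,\cdot)$. A legal move takes a particle from a vertex holding more than $\kappa(x)$ particles and moves it by the next unused instruction there. The final configuration, and the number of moves from each vertex, do not depend on the order of the legal moves.

## 3. Concentration of the odometer

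**Lemma 3.** Run $n$ walkers with arbitrary capacities, and let $a_1,\dots,a_n$ be their settling places. Fix $x\in U$, let $u$ be the total number of steps from $x$, and let $m=\mathbb Eu$. Suppose that $g\ge G_U(x,x)$ and that $\sum_kG_U(a_k,x)^2\le b$ almost surely. Then, with an absolute constant $C$,
$$\mathbb P\Big(|u-m|>\tfrac14m+C(\sqrt{bt}+gt)\Big)\le4e^{-t}\qquad(t>0).$$

*Proof.* Let $\eta_k$ be the configuration after $k$ walkers and $\mathcal F_k$ their history. Let $Y_k$ be the number of steps from $x$ taken by walker $k$. Let $F_j(\eta)$ be the expected number of steps from $x$ when $j$ further walkers are added to $\eta$. Put
$$Z_k=F_{n-k}(\eta_k)-F_{n-k}(\eta_{k-1}).$$
We claim that
$$0\le Z_k\le G_U(a_k,x)\le g.\tag{3.1}$$
Fix the values of $\eta_{k-1}$ and $a_k$. To stabilize $\eta_{k-1}+\mathbf 1_{a_k}+(n-k)\mathbf 1_o$, first make the moves that stabilize $\eta_{k-1}+(n-k)\mathbf 1_o$. They remain legal. Then let the extra particle walk from $a_k$ on unused instructions. It moves only from full vertices, and these lie in $U$. So its expected number of steps from $x$ is at most $G_U(a_k,x)$. This proves (3.1).

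We have $\mathbb E[u\mid\mathcal F_k]=\sum_{i\le k}Y_i+F_{n-k}(\eta_k)$, which differs from $Y_k+Z_k$ by an $\mathcal F_{k-1}$-measurable quantity. Define
$$S=\sum_k\mathbb E[Y_k\mid\mathcal F_{k-1}],\qquad M=\sum_k\big(Z_k-\mathbb E[Z_k\mid\mathcal F_{k-1}]\big).$$
Summing the increments of $\mathbb E[u\mid\mathcal F_k]$ gives $u-m=(u-S)+M$. In particular $S=m+M$.

*Bound on $M$.* Let $|\lambda|\le1/(2g)$. Since $e^{y-y^2}\le1+y$ for $|y|\le\frac12$,
$$\mathbb E\big[e^{\lambda Z_k-\lambda^2Z_k^2}\mid\mathcal F_{k-1}\big]\le e^{\lambda\mathbb E[Z_k\mid\mathcal F_{k-1}]}.$$
By (3.1), $\sum Z_k^2\le b$, so $\mathbb Ee^{\lambda M}\le e^{\lambda^2b}$. Take $|\lambda|=\min(\sqrt{t/b},1/(2g))$. Then $|M|\le2\sqrt{bt}+2gt$ with probability at least $1-2e^{-t}$.

*Bound on $u-S$.* Again let $|\lambda|\le1/(2g)$, and put $\phi(j)=e^{\lambda j}-1-\lambda j$. Then $\phi(j)-\phi(j-1)\le\lambda^2je^{|\lambda|j}$.

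Write $\phi(Y_k)$ as the sum of $\phi(j)-\phi(j-1)$ over the steps of walker $k$ from $x$, where $j$ counts the current step and its later steps from $x$. At each such step, $j$ is conditionally dominated by a geometric variable $H\ge1$ of mean $g$. Moreover
$$\mathbb E[He^{|\lambda|H}]\le\frac eg\sum_{j\ge1}je^{-j/(2g)}\le11g.$$
Hence $\mathbb E[\phi(Y_k)\mid\mathcal F_{k-1}]\le11\lambda^2g\,\mathbb E[Y_k\mid\mathcal F_{k-1}]$, and so
$$\mathbb E\exp\big(\lambda(u-S)-11\lambda^2gS\big)\le1.$$
Take $|\lambda|=1/(44g)$. Then $|u-S|\le S/4+44gt$ with probability at least $1-2e^{-t}$. The two bounds and $S=m+M$ give the lemma. ∎

Now let $\kappa\equiv1$, so that the $a_k$ are distinct. For $d\ge4$, (2.3) allows $g=C$ and $b=C\log n$, because
$$\sum_{a\in U}G(a,x)^2\le C\sum_{1\le 2^i\le4n}2^{i(4-d)}\le C\log n.\tag{3.2}$$
For $d=3,2,1$, (2.2) allows $g=C$, $C\log n$, $Cn$ respectively, and we take $b=ng^2$. With $C_1$ large, define
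$$K=K_n=\begin{cases}C_1\log n,&d\ge4,\\ C_1\,g\sqrt{n\log n},&d\le3.\end{cases}$$
In every dimension $K_n=o(n^{2/d})$. Lemma 3 with $t=(d+3)\log n$ gives
$$\mathbb P\big(|u_n(x)-m_n(x)|>\tfrac14m_n(x)+K\big)\le4n^{-d-3}.\tag{3.3}$$

**Proposition 4.** For large $n$, we have $v_n\le m_n\le v_n+3K$. With probability at least $1-Cn^{-3}$,
$$\tfrac34v_n-K\le u_n\le\tfrac54v_n+5K\quad\text{at every vertex}.$$

*Proof.* We already know $v_n\le m_n$. Let $W=\{m_n-v_n>2K\}\subset U$. For $x\in W$, (3.3) gives
$$\mathbb P(x\in A_n)\ge\mathbb P(u_n(x)>0)\ge1-4n^{-d-3}.$$
By (2.4) and $\sigma_n\le1$, it follows that $\Delta(m_n-v_n)\ge-4n^{-d-3}$ on $W$. Optional stopping and (2.2) give
$$m_n(x)-v_n(x)\le2K+4n^{-d-3}\,\mathbb E_x\tau_W\le3K.$$
The last assertion follows from (3.3) and a union bound over $U$. ∎

## 4. Harnack-type estimates

We now pass from odometers to their supports. The first lemma is the analogue of the good-annulus estimate of [BG1].

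**Lemma 5.** There is $\alpha\in(0,1)$ with the following property. If $R\ge1$ and $|S\cap B(y,R)|\le\alpha R^d$, then with probability at least $\frac12$ the walk from $y$ visits $B(y,R)\setminus S$ before leaving $B(y,R)$.

*Proof.* Let $t=\lfloor\theta R^2\rfloor$, with $\theta$ so small that (2.1) gives $\mathbb P_y(\tau_{B(y,R)}\le t)\le\frac14$. If $t\ge1$, then for small $\alpha$,
$$P^t(y,S\cap B(y,R))\le C\alpha\theta^{-d/2}\le\tfrac14 .$$
If $t=0$, then $R$ is bounded, and $S\cap B(y,R)$ is empty for small $\alpha$. ∎

We also need a cutoff function. For $R\ge1$, let $\psi=\psi_{y,R}$ be the probability of hitting $B(y,R)$ before leaving $B(y,2R)$, as a function of the starting point.

The function $\Delta\psi$ is supported in $B(y,3R)$ and has sum zero. It is nonpositive on $B(y,R)$, zero on $B(y,2R)\setminus B(y,R)$, and nonnegative elsewhere. So $\sum(\Delta\psi)_+$ equals the Dirichlet energy $-\sum\psi\Delta\psi$. Comparison with the energy of $\min\{1,(2-\operatorname{dist}(y,\cdot)/R)_+\}$ gives
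$$\sum(\Delta\psi)_+\le CR^{d-2}.\tag{4.1}$$

**Lemma 6.** If $x\in D_n$ and $a\ge1$, then $B(x,C\sqrt a)$ contains either $o$ or a vertex where $v_n\ge a$.

*Proof.* Suppose that $R\ge1$, $o\notin B(y,3R)$ and $M:=\max_{B(y,3R)}v_n\le\varepsilon_0R^2$. For a small constant $\varepsilon_0$, (4.1) gives
$$|D_n\cap B(y,R)|\le\sum\sigma_n\psi_{y,R}=\sum v_n\Delta\psi_{y,R}\le\alpha R^d.$$
Stop the walk from $y$ when it leaves $D_n\cap B(y,R)$. By Lemma 5, it stops at a zero of $v_n$ with probability at least $\frac12$. Since $v_n$ is subharmonic off $o$, we get $v_n(y)\le M/2$.

Consequently, if $v_n(y)\ge2^j$ with $j\ge0$, then the ball of radius $3(2^{j+1}/\varepsilon_0)^{1/2}$ about $y$ contains $o$ or a vertex where $v_n\ge2^{j+1}$. If $x\in D_n\setminus\{o\}$, then $\Delta v_n(x)=1$, so $v_n\ge1$ somewhere in $B(x,1)$. Iterate from there until $2^j\ge a$. The radii sum to at most $C\sqrt a$. ∎

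The next lemma is the random counterpart. Related estimates on $\mathbb Z^d$, in terms of particle counts, appear in [JLS2, AG1].

**Lemma 7.** There is $\varepsilon_1>0$ such that, for all integers $\rho\ge1$ and all $z$ with $o\notin B(z,3\rho)$,
$$\mathbb P\Big(z\in A_n,\ \max_{B(z,3\rho)}u_n\le\varepsilon_1\rho^2\Big)\le\begin{cases}Ce^{-c\rho^2},&d\ge3,\\ Ce^{-c\rho},&d\le2.\end{cases}$$

*Proof.* We may assume that $\rho$ is large. Let $W_j$ be the number of the $n$ walkers that reach $B(z,j)$ at or before settling. It is nondecreasing in $j$. If $z\in A_n$, then connectedness of $A_n$ gives
$$W_j\ge|A_n\cap B(z,j)|\ge j+1\qquad(0\le j\le\rho).\tag{4.2}$$
Let $\beta\in(0,1)$ be a small constant, chosen in Step 3.

*Step 1: a small odometer admits few walkers.* Let $\psi=\psi_{z,\rho}$ and $f=1+\psi$. For a walk $(\omega_t)$ from $o$, the process
$$f(\omega_t)\prod_{s<t}\frac{f(\omega_s)}{Pf(\omega_s)}$$
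is a positive martingale starting at $1$. For each walker, stop it on settling or on reaching $B(z,\rho)$. The product of the $n$ stopped values has expectation at most $1$.

Since $Pf/f\le\exp((\Delta\psi)_+)$, this product is at least $2^{W_\rho}\exp(-\sum u_n(\Delta\psi)_+)$. By (4.1), if $\varepsilon_1$ is small in terms of $\beta$,
$$\mathbb P\Big(W_\rho>\beta\rho^d,\ \max_{B(z,3\rho)}u_n\le\varepsilon_1\rho^2\Big)\le2^{-\beta\rho^d}e^{C\varepsilon_1\rho^d}\le e^{-\beta\rho^d/2}.$$
It remains to bound the probability of $E=\{z\in A_n,\ W_\rho\le\beta\rho^d\}$. For $d=1$ this event is empty by (4.2), so assume $d\ge2$.

*Step 2: crossing one annulus.* For $Q\in\{1,2,4,\dots\}$, let
$$I_Q=\{0\le j\le\rho:\ Q\le W_j<2Q\}.$$
This is an interval of integers. Fix $Q$ and a deterministic interval $I=\{i,\dots,j\}\subset[0,\rho]$ with $h$ elements, where $C_0Q^{1/d}\le h\le2Q$. We claim that, for a large constant $C_0$,
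$$\mathbb P(I_Q=I)\le\exp\big(-c\,(Q^{d-2}h^d)^{1/(d-1)}\big).\tag{4.3}$$
Put
$$R=\Big\lceil\Big(\frac{16Q}{\alpha h}\Big)^{1/(d-1)}\Big\rceil,\qquad J=\Big\lfloor\frac{h-1}{2R+1}\Big\rfloor.$$
Then $h/R\ge c(h^d/Q)^{1/(d-1)}$. Choose $C_0$ so that $h/R\ge32$. Then $J\ge h/(4R)\ge8$. The annulus $B(z,j)\setminus B(z,i)$ contains $J$ disjoint shells, each made of $2R+1$ consecutive spheres.

Call the first $2Q$ walkers to reach $B(z,j)$ *trials*. A trial *succeeds* if it reaches $B(z,i)$. When a trial begins, fewer than $2Q$ vertices of $B(z,j)$ are occupied. So at least $J/2$ of the shells each contain at most $4Q/J\le16QR/h\le\alpha R^d$ occupied vertices.

Apply Lemma 5 when the walker first reaches the middle sphere of each such shell. Given the past, a trial succeeds with probability at most $2^{-J/2}$. On $\{I_Q=I\}$ at least $Q$ trials succeed. This has probability at most $2^{2Q}2^{-JQ/2}\le2^{-JQ/4}$, which proves (4.3).

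*Step 3: some annulus is costly.* On $E$, the lengths $h_Q=|I_Q|$ satisfy $h_Q\le2Q$ by (4.2), and $\sum_{Q\le\beta\rho^d}h_Q=\rho+1$.

Let $d\ge3$ and let $\theta$ be a small constant. We claim that some $Q$ satisfies both
$$h_Q\ge C_0Q^{1/d}\quad\text{and}\quad Q^{d-2}h_Q^d\ge(\theta\rho)^{2d-2}.$$
Otherwise, summing over dyadic $Q$,
$$\rho+1\le\sum_{Q\le\theta\rho}2Q+\sum_{Q\le\beta\rho^d}C_0Q^{1/d}+\sum_{Q>\theta\rho}\theta\rho\Big(\frac{\theta\rho}{Q}\Big)^{(d-2)/d}\le C(\theta+\beta^{1/d})\rho.$$
This is false for small $\theta$ and $\beta$. There are at most $C\rho^3$ pairs $(Q,I)$, so (4.3) gives $\mathbb P(E)\le Ce^{-c\rho^2}$.

For $d=2$, some $Q$ satisfies $h_Q\ge\max(C_0\sqrt Q,\sqrt\rho)$. Otherwise $\rho+1\le C\sqrt\beta\,\rho+C\sqrt\rho\log\rho$, which is false for small $\beta$ and large $\rho$. Now (4.3) gives $\mathbb P(E)\le Ce^{-c\rho}$. ∎

**Proposition 8.** For every $d\ge1$, almost surely for all large $n$,
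$$\{v_n\ge2K_n\}\subset A_n\subset\{z:\operatorname{dist}(z,D_n)\le C\sqrt{K_n}\}.$$

*Proof.* On the event of Proposition 4, we have $u_n>0$ on $\{v_n\ge2K\}$ and $u_n\le5K$ off $D_n$. Take $\rho=\lceil C\sqrt K\rceil$, with $C$ so large that $\varepsilon_1\rho^2\ge5K$ and the bound of Lemma 7 is $O(n^{-d-3})$. Apply that lemma to each $z\in U$ with $\operatorname{dist}(z,D_n)>3\rho$, noting that $o\in D_n$. The total failure probability is $O(n^{-3})$, and Borel–Cantelli finishes the proof. ∎

## 5. Proof of Theorem 2

Here $K_n=C_1\log n$. By Lemma 6, every point of $D_n$ lies within $C\sqrt{K_n}$ of $\{o\}\cup\{v_n\ge2K_n\}$. Together with Proposition 8, this proves part 1.

For part 2 we force a tentacle to grow, as in [AG2]. Let $\ell=\lfloor\theta\sqrt{\log n}\rfloor$, with $\theta$ small, and let $\Sigma=\{z:\operatorname{dist}(z,D_n)=\ell\}$.

*Many possible locations.* A walk from $x\in D_n$ must hit $\Sigma$, so $\sum_{z\in\Sigma}G(x,z)\ge1$. Summing over $x\in D_n$ and using (2.3) and (2.5) gives $|\Sigma|\ge cn^{1-2/d}\ge c\sqrt n$. Put $R=\lfloor n^{1/(4d)}\rfloor$. By the volume bound, we can greedily choose $z_1,\dots,z_R\in\Sigma$ at mutual distances greater than $R$.

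By Lemma 6 and $v_n(o)\ge n-1$, there are vertices $x_i$ with
$$v_n(x_i)\ge\ell^2,\qquad\operatorname{dist}(x_i,z_i)\le L:=\lceil C\ell\rceil,$$
where $C$ does not depend on $\theta$. For large $n$ the $x_i$ are at least $R/2$ apart. Hence $\sum_jG(x_i,x_j)\le C$ by (2.3).

*Storing particles.* Run $n$ walkers with capacity $L+1$ at each $x_i$ and capacity $1$ elsewhere. Let $u'$ be the odometer and $m'=\mathbb Eu'$. As in (2.4),
$$n\mathbf 1_o+\Delta m'\le1+L\sum_j\mathbf 1_{x_j}.$$
So $m'+L\sum_jG(\cdot,x_j)$ is a supersolution, and it dominates $v_n$. Therefore $m'(x_i)\ge\ell^2-CL\ge\ell^2/2$.

By (3.2), Lemma 3 applies at $x_i$ with $g=C$ and $b=C\log n+CL$. Take $t=\sqrt{\log n}$, so that $\sqrt{bt}+gt=o(\ell^2)$. Then $\mathbb P(u'(x_i)=0)\le4e^{-t}$ for large $n$. A vertex with positive odometer is full. By Markov's inequality, with probability tending to one at least $R/2$ of the $x_i$ are full.

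*Releasing them.* Restore all capacities to $1$ and release the excess particles one at a time. All earlier moves were legal for capacity $1$, so the final cluster has the law of $A_n$.

Fix a geodesic from each full $x_i$ to $z_i$. With probability at least $p_0^{L^2}$, the walks assigned to all $L$ excess particles at $x_i$ begin by following this geodesic. In that case the geodesic is filled, and $z_i$ is occupied. These events are conditionally independent for different $i$. Since $p_0^{L^2}\ge n^{-C\theta^2}$, we have $Rp_0^{L^2}\to\infty$ for small $\theta$. So some $z_i$ is occupied with probability tending to one. ∎

## 6. Proof of Theorem 1

Replacing $\mu$ by $(\mu+\delta_o)/2$ leaves IDLA unchanged. It halves the operator $\mathcal L$ below, which does not affect $\Omega$. So assume $\mu(o)>0$. Put $\pi_r=T_{1/r}\circ\pi$.

### 6.1. Standard facts

*Random walk.* Besides (H), we have $P^t(x,y)\ge ct^{-d/2}$ for $\operatorname{dist}(x,y)\le\sqrt t$, and the elliptic Harnack inequality holds [HS, De]. The latter gives $\gamma>0$ such that, if $f$ is harmonic on $B(x,R)$ and $y\in B(x,R/2)$,
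$$|f(x)-f(y)|\le C(\operatorname{dist}(x,y)/R)^\gamma\max_{B(x,R+1)}|f|.\tag{6.1}$$
For $\operatorname{dist}(o,y)\le\sqrt t\le R/2$, the strong Markov property at the exit time gives $P^t_{B(o,R)}(o,y)\ge ct^{-d/2}-CR^{-d}$. Sum this over $t\in[\theta R^2,2\theta R^2]$, with $\theta$ small. For large $R$ we obtain
$$G_{B(o,R)}(o,y)\ge cR^{2-d}\qquad(y\in B(o,cR)).\tag{6.2}$$

*Geometry.* Put $\|\xi\|=\max_i|\xi_i|^{1/i}$. Guivarc'h's estimate (see [Br, §2]) gives
$$c\|\pi(x)^{-1}\pi(y)\|-C\le\operatorname{dist}(x,y)\le C\|\pi(x)^{-1}\pi(y)\|+C.\tag{6.3}$$
So if $\pi_r(x_r)\to\xi$ and $\pi_r(y_r)\to\xi'$, every limit point of $\operatorname{dist}(x_r,y_r)/r$ is comparable to $\|\xi^{-1}*\xi'\|$.

Tile $N$ by translates of a bounded fundamental domain of $\Lambda$. This shows that every $\xi\in N$ is a limit of points $\pi_r(x_r)$, and that $r^{-d}\sum_xf(\pi_rx)\to\int f$ for $f\in C_c(N)$.

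### 6.2. The limiting operator

This is the usual corrector construction, developed for these groups by Alexopoulos [Al].

Write $e_js=z(j,s)e_{js}$ with $z(j,s)\in\Lambda$. The chain $j\mapsto js$ on $\mathcal J$ is symmetric and irreducible. So its Poisson equation is solvable for every right-hand side of mean zero.

The map $\xi\mapsto\xi_1$ is a homomorphism, and $z(js,s^{-1})=z(j,s)^{-1}$. Hence $\sum_{j,s}\mu(s)z(j,s)_1=0$. We can therefore choose $\chi_j\in V_1$ such that $y(j,s)=\chi_j^{-1}z(j,s)\chi_{js}$ satisfies
$$\sum_s\mu(s)\,y(j,s)_1=0\qquad\text{for each }j.$$
Since $y(js,s^{-1})=-y(j,s)$, we also have $\sum_{j,s}\mu(s)y(j,s)_2=0$. Define
$$\mathcal L=\frac1{2|\mathcal J|}\sum_{j,s}\mu(s)X_{y(j,s)_1}^2.\tag{6.4}$$

Along a path from $o$ to $z\in\Lambda$, the vectors $y(j,s)_1$ sum to $z_1$. So they span $V_1$, and $\mathcal L$ is hypoelliptic by Hörmander's theorem. It is also symmetric, left-invariant and homogeneous of degree two.

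We will use the weak maximum principle: if $O$ is bounded and open, $f\in C(\overline O)$, and $\mathcal Lf\ge0$ in $O$ as a distribution, then $f\le\max_{\partial O}f$. For smooth $f$ this follows by adding $\varepsilon|\xi_1|^2$. The general case follows by averaging left translates of $f$ against a mollifier.

**Lemma 9.** For $f\in C_c^\infty(N)$ there are functions $f_r$ on $\Gamma$, supported in $B(o,C_fr)$, such that $f_r-f\circ\pi_r\to0$ and $r^2\Delta f_r-(\mathcal Lf)\circ\pi_r\to0$ uniformly.

*Proof.* Put $\Phi_r(ze_j)=T_{1/r}(z\chi_j)$. Then $\Phi_r-\pi_r\to0$ uniformly on $B(o,Cr)$, for any fixed $C$. For $x\in\Lambda e_j$,
$$\Phi_r(xs)=\Phi_r(x)*_r\big(r^{-1}y(j,s)_1+r^{-2}y(j,s)_2+O(r^{-3})\big).$$
Expand $f$ to second order using the left-invariant vector fields of $*_r$. These converge smoothly on compact sets to those of $*$. The term of order $r^{-1}$ averages to exactly zero over $s$. Therefore, uniformly,
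$$r^2\Delta(f\circ\Phi_r)(x)=(\mathcal L_jf)(\Phi_rx)+o(1),\qquad\mathcal L_j=\sum_s\mu(s)\big(X_{y(j,s)_2}+\tfrac12X^2_{y(j,s)_1}\big).$$
The average of the $\mathcal L_j$ is $\mathcal L$. So there are $f^{(j)}\in C_c^\infty(N)$ with $\sum_s\mu(s)(f^{(js)}-f^{(j)})=\mathcal Lf-\mathcal L_jf$. Take $f_r(x)=(f+r^{-2}f^{(j)})(\Phi_rx)$ for $x\in\Lambda e_j$. ∎

### 6.3. Convergence of the sandpile

For large real $r$, write $v=v_{r^d}$ and $D=D_{r^d}$. We need five estimates.

**(a) Upper bounds.** We have $v\le r^dG_D(o,\cdot)$ and $|D|\le r^d$. By (2.2), for fixed $\varepsilon\in(0,1]$ and large $r$,
$$v\le C_\varepsilon r^2\ \text{ off }B(o,\varepsilon r),\qquad\sum_{B(o,\varepsilon r)}v\le C\sqrt\varepsilon\,r^{d+2}.$$
For the second bound, estimate $P_D^t(o,B(o,\varepsilon r))$ by $1$ when $t\le\varepsilon r^2$, and by $C\varepsilon^{d/2}e^{-ct/r^2}$ afterwards.

**(b) Bounded support.** Apply Lemma 6 with $a$ a large multiple of $r^2$, and use (a) with $\varepsilon=1$. This gives $D\subset B(o,Cr)$.

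**(c) Equicontinuity.** Suppose $\operatorname{dist}(o,x)\ge\varepsilon r$ and $\operatorname{dist}(x,y)\le\theta r$, with $\theta$ small in terms of $\varepsilon$. On $B(x,\sqrt\theta r)$ we have $|\Delta v|\le1$. By (2.2), $v$ differs there by at most $C\theta r^2$ from the harmonic function with the same boundary values. So (6.1) gives
$$|v(x)-v(y)|\le C_\varepsilon(\theta+\theta^{\gamma/2})r^2 .$$

**(d) Positivity near $o$.** For $B=B(o,\theta r)$, the maximum principle gives $v(y)\ge r^dG_B(o,y)-\mathbb E_y\tau_B$. On $B(o,c\theta r)$ this is at least $(c\theta^{-d}-C)\theta^2r^2$, by (6.2) and (2.2). Fixing $\theta$ small, we find $\theta_0>0$ with $v\ge cr^2$ on $B(o,\theta_0r)$.

**(e) Strict growth near $o$.** For $\lambda>1$, the function $v_{(\lambda r)^d}-v$ is nonnegative. By (d), its Laplacian is at most $-(\lambda^d-1)r^d\mathbf 1_o$ on $B(o,\theta_0r)$. By (6.2), the function is at least $c(\lambda^d-1)r^2$ on $B(o,c\theta_0r)$.

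By (a), (c), (6.3) and the Arzelà–Ascoli argument, every sequence $r\to\infty$ has a subsequence along which
$$r^{-2}v_{r^d}(x_r)\to w(\xi)\quad\text{whenever }\pi_r(x_r)\to\xi\ne0.\tag{6.5}$$
The limit $w$ is nonnegative and continuous off $0$. By (a), (b) and (d), it is integrable, compactly supported and positive near $0$.

Along a further subsequence, the measures $r^{-d}\sum_x\sigma_{r^d}(x)\delta_{\pi_rx}$ converge weakly to a measure with a density $\sigma$. Summation by parts gives
$$r^{-d}\sum\sigma_{r^d}f_r-f_r(o)=r^{-d}\sum(r^{-2}v)(r^2\Delta f_r).$$
Pass to the limit using Lemma 9, with (a) controlling the contribution near $o$. We obtain
$$\mathcal Lw=\sigma-\delta_0,\qquad0\le\sigma\le1,\qquad\sigma=1\ \text{ a.e. on }\{w>0\}.\tag{6.6}$$

These properties determine $w$. Indeed, let $w'$ be another function with the same properties. Then $\mathcal L(w-w')=0$ near $0$, so $w-w'$ extends continuously across $0$ by hypoellipticity. On the bounded open set $\{w-w'>0\}$ we have $\mathcal L(w-w')\ge0$, so this set is empty by the maximum principle. By symmetry $w=w'$. In particular, (6.5) holds without passing to a subsequence.

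### 6.4. The shape is strictly star-shaped

Let $\Omega=\{w>0\}\cup\{0\}$ and fix $\lambda>1$. By (6.5), $r^{-2}v_{(\lambda r)^d}$ converges to $w_\lambda=\lambda^2w\circ T_{1/\lambda}$. Off $0$, this function is positive exactly on $T_\lambda\Omega$ and satisfies $\mathcal Lw_\lambda\le1$.

By (d) and (e), there is a small open neighbourhood $O$ of $0$ such that $w>0$ and $w_\lambda\ge w+c(\lambda^d-1)$ on $\overline O\setminus\{0\}$.

We compare $w_\lambda$ with the left translates $w^h(\xi)=w(h*\xi)$. For $h$ close to $0$, the pole of $w^h$ lies in $O$, and $w^h<w_\lambda$ on $\partial O$. On the bounded open set $\{w^h>w_\lambda\}\setminus\overline O$, we have $\mathcal Lw^h=1\ge\mathcal Lw_\lambda$. So this set is empty by the maximum principle.

If $\xi\in\overline\Omega\setminus\overline O$, there are arbitrarily small $h$ with $h*\xi\in\Omega$. Then $w_\lambda(\xi)\ge w^h(\xi)>0$. Also $\overline O\subset T_\lambda\Omega$. Therefore
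$$\overline\Omega\subset T_\lambda\Omega\qquad(\lambda>1).\tag{6.7}$$

It follows that $|\partial\Omega|\le(\lambda^d-1)|\Omega|$ for all $\lambda>1$, so $|\partial\Omega|=0$. Off $\overline\Omega$ we have $w=0$, and hence $\sigma=0$. Thus $\sigma=\mathbf 1_\Omega$ almost everywhere. Testing (6.6) against a function equal to $1$ near $\overline\Omega$ gives $|\Omega|=1$. This proves the deterministic assertions of Theorem 1.

### 6.5. The two inclusions

Let $r=n^{1/d}$, and recall that $K_n=o(r^2)$. Work on the almost sure event of Proposition 8.

*Inner inclusion.* By (6.7), $T_{1-\varepsilon}\overline\Omega$ is a compact subset of $\Omega$. By (6.5) and (d), for large $n$,
$$v_n\ge c_\varepsilon r^2\ge2K_n\quad\text{on }\pi_r^{-1}(T_{1-\varepsilon}\overline\Omega).$$
So this set lies in $A_n$.

*Outer inclusion.* Let $z_n\in A_n$. By Proposition 8 there are $x_n\in D_n$ with $\operatorname{dist}(x_n,z_n)=o(r)$. By (b), the points $\pi_r(z_n)$ are bounded. Let $\xi\ne0$ be a subsequential limit. Then $\pi_r(x_n)\to\xi$ along the same subsequence.

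Fix a small $\theta>0$. Lemma 6 gives $y_n\in B(x_n,C\theta r)$ with $v_n(y_n)\ge\theta^2r^2$, since this ball does not contain $o$. By (6.3) and (6.5), a limit point $\xi'$ of $\pi_r(y_n)$ satisfies $w(\xi')\ge\theta^2$ and $\|\xi^{-1}*\xi'\|\le C\theta$. Letting $\theta\to0$ shows that $\xi\in\overline\Omega$.

So all limit points of all such sequences lie in $\overline\Omega$. By (6.7), this is contained in the open set $T_{1+\varepsilon}\Omega$. Hence $\pi_r(A_n)\subset T_{1+\varepsilon}\Omega$ for all large $n$. ∎

## 7. The Heisenberg group

Take simple random walk on the discrete Heisenberg group with its standard generators. In suitable coordinates $(x,y,t)$, the operator $\mathcal L$ is a multiple of
$$(\partial_x+2y\partial_t)^2+(\partial_y-2x\partial_t)^2 .$$

By uniqueness, $\Omega$ is invariant under rotations about the $t$-axis. The limit of the balls of any word metric projects to a polygon in the $(x,y)$-plane, by Pansu's theorem (see [Br]). So $\Omega$ is not such a limit.

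The fundamental solution of $\mathcal L$ is a multiple of $(s^2+t^2)^{-1/2}$, where $s=x^2+y^2$ [Fo]. The polynomial $2t^2-s^2$ is $\mathcal L$-harmonic and vanishes at $0$, so its integral over $\Omega$ is zero. Its integral over a superlevel set $\{s^2+t^2<a^2\}$ of the fundamental solution is a positive multiple of
$$\iint_{s>0,\ s^2+t^2<a^2}(2t^2-s^2)\,ds\,dt=\iint_{s>0,\ s^2+t^2<a^2}t^2\,ds\,dt>0.$$
So $\Omega$ is not such a set either. The description of the shape by the Green function, valid on $\mathbb Z^d$ for $d\ge3$ and in the sense of [BB] on groups of exponential growth, fails on the Heisenberg group.
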